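\documentclass[oneside,11pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dO}{{\partial\Omega}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\gm}{\mathsf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ai}{Ai}
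\DeclareMathOperator{\WF}{WF}

\title[Absence of Inertial Modes]{Absence of Inertial Modes in Generic Convex Containers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An inertial mode is a time-harmonic oscillation, of finite energy, of an ideal incompressible fluid in a rigidly rotating container. In an ellipsoid these modes, together with the stationary flows, are complete. The question of completeness in other containers goes back to Greenspan (1968), and it is expected that a container of general shape has no inertial modes at all. We prove this for convex containers: for a dense $G_\delta$ set of smooth strictly convex bodies in $\R^3$, the Poincar\'e operator has no non-zero eigenvalue. We assume neither symmetry of the container nor regularity of the modes. The main tool is a construction of whispering gallery waves which pass through the critical latitudes, where the wall is characteristic, and escape to infinite frequency.
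\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An inertial mode of a bounded container $\Omega\subset\R^3$ is a non-zero solution $e^{i\omega t}v(x)$, with $v\in L^2$ and $\omega\neq0$, of the linearized Euler equations in a rotating frame,
\begin{equation}\label{eq:euler}
 \partial_tv+e_3\times v=-\nabla p,\qquad \dv v=0,\qquad v\cdot n=0\ \text{ on }\dO .
\end{equation}
Here $e_3$ is the direction of the rotation axis and $n$ is the outer unit normal. The pressure of a mode solves a wave equation in the space variables, with a boundary condition on a closed surface. This problem is ill-posed, and no general principle guarantees that it has solutions.

Poincar\'e \cite{Poi} and Bryan \cite{Bry} found polynomial modes in spheroids. Greenspan \cite{Gre} based his theory of contained rotating flows on expansions in inertial modes, and left their completeness as an open question. For ellipsoids, completeness was proved by Backus and Rieutord \cite{BR} and by Ivers \cite{Ive}; see also Colin de Verdi\`ere and Vidal \cite{CV}. On the other hand, since the work of Stewartson and Rickard \cite{SR} and the discovery of wave attractors \cite{ML,RGV}, square integrable modes have been regarded as exceptional.

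Most rigorous results in this direction concern planar models. There the solutions of the wave equation are sums of two functions of one variable, and the problem reduces to a map of the circle. This line of work starts with John \cite{Joh}, Sobolev \cite{Sob}, Aleksandryan \cite{Ale} and Ralston \cite{Ral}. A microlocal theory of attractors is due to Colin de Verdi\`ere and Saint-Raymond \cite{CS} and Dyatlov and Zworski \cite{DZ} on closed surfaces, and to Dyatlov, Wang and Zworski \cite{DWZ} in planar domains. In three dimensions, Troitskaya \cite{Tro1,Tro2} found continuous spectrum in special domains with edges. Attractors in containers without rotational symmetry have been studied numerically, see \cite{FL}. To our knowledge, not a single smooth bounded container without inertial modes was known.

We show that, in the sense of Baire, almost every smooth convex container is of this kind.

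\subsection{Main theorems}

\subsubsection*{Containers}
Let $\cK$ be the set of bounded convex open sets in $\R^3$ whose boundary is smooth and has positive Gauss curvature. Support functions identify $\cK$ with an open subset of $C^\infty(S^2)$, so $\cK$ is a Baire space. Convergence $\Omega_i\to\Omega$ means that $\Omega_i=\Phi_i(\Omega)$ with diffeomorphisms $\Phi_i\to\Id$ in $C^\infty$. Containers with real analytic boundary are dense.

\subsubsection*{The Poincar\'e operator}
Let $H(\Omega)$ be the orthogonal complement of $\nabla H^1(\Omega)$ in $L^2(\Omega;\C^3)$, let $\Pi$ be the orthogonal projection onto $H(\Omega)$, and write $Jv=e_3\times v$. The \textbf{Poincar\'e operator}
\[ \cP_\Omega=\Pi\, iJ:H(\Omega)\to H(\Omega) \]
is bounded and self-adjoint, and \eqref{eq:euler} reads $\partial_tv=i\cP_\Omega v$. Its spectrum is always $[-1,1]$, see \cite{Ral,CV}. Its kernel consists of the stationary, or geostrophic, flows. Its other eigenvectors are the inertial modes.

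\begin{theorem}\label{thm:main}
The set of $\Omega\in\cK$ for which $\cP_\Omega$ has no non-zero eigenvalue is a dense $G_\delta$ subset of $\cK$.
\end{theorem}

For these containers the spectrum is purely continuous on the orthogonal complement of the geostrophic flows. In particular, a deformation of the ball that is arbitrarily small in $C^\infty$ can destroy all of its inertial modes at once. In such a container every non-stationary motion develops small scales.

\begin{corollary}\label{cor:cascade}
Let $\Omega$ belong to the set in Theorem \ref{thm:main}, and let $v(t)\in H(\Omega)$ be a non-stationary solution of \eqref{eq:euler}. Then for every $s>0$
\[ \frac1T\int_0^T\|v(t)\|^2_{H^s(\Omega)}\,dt\longrightarrow\infty\qquad(T\to\infty). \]
\end{corollary}

\subsubsection*{Scope of the result}
The theorem makes no statement about any particular container, or about non-convex ones. It does not decide whether the continuous spectrum is absolutely continuous.

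\subsection{Outline of the paper}
Section \ref{sec:setting} fixes the notation and Section \ref{sec:outline} explains the strategy. Section \ref{sec:traces} treats the boundary values of modes, using a uniqueness lemma from Appendix \ref{app}. Section \ref{sec:gliding} studies rays gliding along the wall, and Section \ref{sec:quasi} constructs waves that follow them. Theorem \ref{thm:main} and Corollary \ref{cor:cascade} are proved in Section \ref{sec:proof}.

\section{Setting}\label{sec:setting}

\subsection{The pressure problem}
The numbers $\pm1$ are never eigenvalues, cf.\ \cite{CV}. Indeed, $\cP_\Omega v=\pm v$ forces $iJv=\pm v$. Since the extension of $v$ by zero is divergence free, its components are then harmonic and compactly supported in horizontal planes, so they vanish. Complex conjugation changes the sign of an eigenvalue. We therefore assume $0<\omega<1$ throughout.

The dot product is taken to be bilinear. We set
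\[ M=(\omega-iJ)^{-1}=c_\omega\,(G+i\omega^{-1}J),\qquad G=I-\omega^{-2}e_3\otimes e_3,\qquad c_\omega=\frac{\omega}{\omega^2-1}<0 . \]
The matrix $M$ is hermitian and $q(\xi)=G\xi\cdot\xi$ is a Lorentzian form. The words null, spacelike and timelike refer to $q$ for covectors and to $\mathsf g=G^{-1}$ for vectors. Let $\Box=\dv G\nabla$ and $L=\dv M\nabla=c_\omega\Box$. The equation $\cP_\Omega v=\omega v$ says that $v=M\nabla p$, where $p\in H^1(\Omega)$ satisfies
\begin{equation}\label{eq:mode}
 \fa(p,\varphi):=\int_\Omega M\nabla p\cdot\nabla\bar\varphi\,dx=0\qquad\text{for all }\varphi\in H^1(\Omega).
\end{equation}
From now on a \textbf{mode} is a non-constant solution $p$ of \eqref{eq:mode}.

\subsection{The wall}
The boundary consists of the \textbf{band} $\cB=\{|n_3|<\omega\}$, which is a timelike annulus, the two spacelike \textbf{caps} $\{\pm n_3>\omega\}$, and the \textbf{critical curves} $\Gamma_\pm=\{n_3=\pm\omega\}$. Put $\Gamma=\Gamma_+\cup\Gamma_-$. Off $\Gamma$ the boundary is non-characteristic, since $n\cdot Mn=c_\omega q(n)\ne0$. So the gradient of a mode has a distributional trace there, and $n\cdot M\nabla p=0$.

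Let $\xi_T$ denote the tangential part of $\xi\in\C^3$. Let $\xi_\pm$ be its components in the eigenlines of $i\,n\times$ with eigenvalues $\pm1$. We write $\nabla_T$ and $\nabla_\pm$ accordingly. The operators $\nabla_\pm$ are elliptic on $\dO$, and
\begin{equation}\label{eq:jac}
 (|\nabla_+f|^2-|\nabla_-f|^2)\,dS=i\,df\wedge d\bar f .
\end{equation}
For tangential $v$ we have $(Jv)_T=n_3\,n\times v$. Hence, off $\Gamma$, the condition $n\cdot M\xi=0$ implies
\begin{equation}\label{eq:rho}
 M\xi=\frac{\xi_+}{\omega-n_3}+\frac{\xi_-}{\omega+n_3}=:M_T\xi_T,\qquad
 M\xi\cdot\bar\xi=\frac{|\xi_+|^2}{\omega-n_3}+\frac{|\xi_-|^2}{\omega+n_3}=:\rho(\xi_T).
\end{equation}
The form $\rho$ is positive definite on the band and indefinite on the caps.

\begin{lemma}\label{lem:coord}
Near each critical curve there are coordinates $(\alpha,\beta,\theta)$, with $\theta\in\R/2\pi\mathbb Z$, in which $\Omega=\{\beta>\alpha^2\}$, $\cB=\{\beta=\alpha^2,\ \alpha>0\}$ and
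\begin{equation}\label{eq:q}
 q=-2m\,\xi_\alpha\xi_\beta+2m'\,\xi_\alpha\xi_\theta+l\,\xi_\theta^2,\qquad m,l>0 .
\end{equation}
They can be chosen analytic if $\dO$ is analytic.
\end{lemma}

\begin{proof}
On $\Gamma$ the null vector $\ell=Gn$ is tangent to $\dO$. The derivative of $q(n)$ along $\ell$ is $2\,\mathrm{II}(\ell,\ell)>0$, where $\mathrm{II}$ is the second fundamental form. So $\ell$ is transversal to $\Gamma$ and points into $\cB$, and $\Gamma$ is spacelike.

Take a spacelike surface containing $\Gamma$, and a defining function of $\Gamma$ in it. Use this function as initial value for $q(d\beta)=0$. Of the two solutions choose the one with $d\beta\parallel n$ on $\Gamma$, and fix the sign so that $d\beta=-|d\beta|n$ there. Then $\beta$ vanishes on the lines through $\Gamma$ with direction $\ell$. So $\beta|_\dO$ vanishes to second order at $\Gamma$, and its second derivative along $\ell$ is $|d\beta|\,\mathrm{II}(\ell,\ell)>0$. Thus $\beta|_\dO=\alpha^2$, where $\alpha$ is a defining function of $\Gamma$ in $\dO$, positive on $\cB$.

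At $\Gamma$ the equation $q(d\alpha+\tau n)=0$ is linear in $\tau$, with slope $2\,d\alpha(\ell)>0$. So $\alpha$ extends off $\dO$ as a solution of $q(d\alpha)=0$, and $m=|d\beta|\,d\alpha(\ell)>0$ on $\Gamma$. Finally, extend a parameter $\theta$ of $\Gamma$ so that it is constant along $G\,d\beta$. Then $d\theta$ is orthogonal and not parallel to the null covector $d\beta$, whence $l>0$.
\end{proof}

\section{Outline of the Proof}\label{sec:outline}

Embedded eigenvalues are usually removed by Fermi's golden rule, as in \cite{CdV,AHS}. That requires control of the resolvent up to the spectrum, which is not available here. We replace it by an argument that involves only one ray at a time.
\begin{enumerate}
\item[(i)] As in \cite{Sim}, the containers with a mode form a countable union of closed sets. If one of these has an interior, then on an open set of containers there is a distinguished mode, whose frequency $E(\Omega)$ is continuous.
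\item[(ii)] Deforming a cap changes $E$ to first order. So after any small deformation of the band, the frequency can be restored by a correction on a cap.
\item[(iii)] Rays gliding along the band are reflected at the critical curves, and define a diffeomorphism of the circle. By (ii) we can make it Morse--Smale at the frequency $E$. Then the wave number grows exponentially, in both directions, along almost every gliding ray.
\item[(iv)] Such a ray carries waves $w_\lambda$ that have wave number of order $\lambda$ at a chosen point and solve \eqref{eq:mode} up to $O(\lambda^{-\infty})$.
\item[(v)] At that point we put a ripple on the wall, in phase with $w_\lambda$. Testing the mode of the rippled container against $w_\lambda$ shows that the original mode has zero velocity on the band. This contradicts a uniqueness theorem.
\end{enumerate}
Two difficulties run through these steps: a mode is only known to lie in $H^1$, and the boundary is characteristic at $\Gamma$. We handle the second by the substitution $\beta=\sigma^2$, after which the boundary is non-characteristic.

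\section{Boundary Values of Modes}\label{sec:traces}

\subsection{A Rellich identity}
For a smooth real vector field $X$ with Jacobian matrix $X'$, and for $f\in H^1(\Omega)$, put
\[ D(X;f)=\int_\Omega\big((\dv X)M-X'M-MX'^{\,t}\big)\nabla f\cdot\nabla\bar f\,dx . \]
This is the derivative at $s=0$ of the quadratic form $\fa$ of $(\Id+sX)\Omega$, pulled back to $\Omega$. If $f\in H^2$ near $\supp X$, then integration by parts gives
\begin{gather}
 D(X;f)=\int_\dO b_X(\nabla f)\,dS+2\Re\int_\Omega Lf\;\overline{Xf}\,dx,\label{eq:rellich}\\
 b_X(\xi)=(X\cdot n)\,M\xi\cdot\bar\xi-2\Re\big((n\cdot M\xi)(X\cdot\bar\xi)\big).\notag
\end{gather}
Expanding, we find
\begin{equation}\label{eq:bX}
 b_X(\xi+\tau n)=b_X(\xi)-c_\omega q(n)\big((X\cdot n)|\tau|^2+2\Re(\tau X\cdot\bar\xi)\big).
\end{equation}

\begin{lemma}\label{lem:trace}
Let $p$ be a mode.
\begin{enumerate}
\item[(a)] The trace of $p$ lies in $H^1_{\rm loc}(\dO\setminus\Gamma)$. If $X$ vanishes near $\Gamma$, then
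\[ D(X;p)=\int_\dO(X\cdot n)\,\rho(\nabla_Tp)\,dS . \]
\item[(b)] Let $\Phi_i\to\Id$ in $C^\infty$. Let $p_i$ be modes of $\Phi_i(\Omega)$, with the same $\omega$, such that $p_i\circ\Phi_i\to p$ in $H^1(\Omega)$. Then the traces converge in $H^1_{\rm loc}(\cB)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $X$ supported in $\Omega$, mollify $p$ and use \eqref{eq:rellich}. Near a point of $\dO\setminus\Gamma$, flatten the boundary. Divide the equation and the boundary condition by the coefficients of their highest normal derivatives, and let $p_\eps$ be a tangential mollification of $p$. Locally $p_\eps\in H^2$ and $p_\eps\to p$ in $H^1$. By Friedrichs' lemma, $Lp_\eps\to0$ in $L^2(\Omega)$ and $n\cdot M\nabla p_\eps\to0$ in $L^2(\dO)$, again locally. By \eqref{eq:rho},
\[ b_X(\xi)=(X\cdot n)\rho(\xi_T)+O\big(|X|\,|n\cdot M\xi|\,(|\xi_T|+|n\cdot M\xi|)\big). \]
Moreover $(\omega^2-n_3^2)\rho(\xi_T)=\omega|\xi_T|^2+n_3(|\xi_+|^2-|\xi_-|^2)$. So for a cutoff $\chi$, \eqref{eq:jac} and Stokes' theorem give
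\[ \Big|\int_\dO\chi^2\rho(\nabla_Tf)\,dS\Big|\ge c\|\chi\nabla_Tf\|^2-C\|f\|\,\|\chi\nabla_Tf\|, \]
with norms in $L^2(\dO\cap\supp\chi)$. Apply \eqref{eq:rellich} to $f=p_\eps-p_{\eps'}$, with $X=\chi^2n$ on $\dO$. This shows that $\chi\nabla_Tp_\eps$ is a Cauchy family in $L^2$. We can now pass to the limit in \eqref{eq:rellich} for $p_\eps$, and use a partition of unity.

(b) Take $X$ as above, supported near a compact subset of $\cB$, and apply (a) to $p_i$ and $(\Phi_i)_*X$. The left hand sides converge to $D(X;p)$. As $\rho$ is positive definite on $\cB$, the functions $\chi\nabla_T(p_i\circ\Phi_i)$ are bounded in $L^2$. So they converge weakly to $\chi\nabla_Tp$. Their norms with respect to $\rho$ converge to the norm of the limit, so the convergence is strong.
\end{proof}

\subsection{The caps}

\begin{proposition}\label{prop:caps}
If $p$ is a mode, then $\rho(\nabla_Tp)$ does not vanish almost everywhere on the union of the caps.
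\end{proposition}

\begin{proof}
Suppose that it does. Fix $x_0\in\Omega$ and let $X_0=x-x_0$. Then $X_0\cdot n>0$ and $D(X_0;p)=\fa(p,p)=0$. We want to use $X_0$ in Lemma \ref{lem:trace}(a), and must exclude a negative contribution from $\Gamma$. We work near $\Gamma_+$, where $\omega-n_3$ is a positive multiple of $\alpha$. Near $\Gamma_-$ one interchanges $\nabla_+$ and $\nabla_-$. Let $0\le\chi\le1$ be a cutoff with small support which equals $1$ near $\Gamma_+$.

\emph{Step 1: the trace of $p$ lies in $H^1(\dO)$.} Let $\zeta\geq 0$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. The fields $\zeta(\alpha/\delta)\alpha\chi X_0$ are bounded in $C^1$ as $\delta\to0$. So Lemma \ref{lem:trace}(a) gives $\int_\cB\chi\alpha\rho(\nabla_Tp)\,dS<\infty$, and $\nabla_+p$ is square integrable on the band side of $\Gamma_+$.

On the upper cap our assumption reads
\begin{equation}\label{eq:qr}
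 |\nabla_+p|^2=\frac{n_3-\omega}{n_3+\omega}\,|\nabla_-p|^2 .
\end{equation}
In particular $|\nabla_Tp|^2\le C(|\nabla_-p|^2-|\nabla_+p|^2)$. With \eqref{eq:jac} and Stokes' theorem this gives Caccioppoli's inequality. If $\Delta$ is a disc of radius $d$ whose double lies in the cap, and $p_{2\Delta}$ is the mean value over $2\Delta$, then
\[ d\int_\Delta|\nabla_Tp|^2\le\frac Cd\int_{2\Delta}|p-p_{2\Delta}|^2\le C\iint_{2\Delta\times2\Delta}\frac{|p(y)-p(y')|^2}{|y-y'|^3}. \]
Sum this over a Whitney covering and use $p\in H^{1/2}(\dO)$. It follows that $|\alpha||\nabla_Tp|^2$ is integrable on the cap side. By \eqref{eq:qr}, so is $|\nabla_+p|^2$.

Near $\Gamma_+$, the distribution $\nabla_+p$ therefore differs from an $L^2$ function by an element of $H^{-1/2}(\dO)$ supported on a curve. Such an element is zero. Since $\nabla_+$ is elliptic, the trace of $p$ is in $H^1$.

\emph{Step 2: for $X=\chi X_0$ we have $D(X;p)\ge\int_\dO(X\cdot n)\rho(\nabla_Tp)\,dS$.} On $\dO$ write $df=d_Tf+\partial_\beta f\,d(\beta-\alpha^2)$, where $d_Tf=(\partial_\alpha f+2\alpha\partial_\beta f)\,d\alpha+\partial_\theta f\,d\theta$. By \eqref{eq:bX},
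\begin{equation}\label{eq:split}
 b_X(\nabla f)\,dS=\big(\kappa\,\alpha|\partial_\beta f|^2+b'(d_Tf,\alpha\partial_\beta f)\big)\,d\alpha\,d\theta .
\end{equation}
Here $\kappa(\alpha,\theta)\ge0$ is smooth, and $b'$ is a hermitian quadratic form with smooth coefficients.

Consider the functions $f$ on $\{\alpha^2<\beta<\beta_0\}$, with $\beta_0$ chosen to cover the support of $\chi$, such that
\begin{equation}\label{eq:class}
 f\in H^1,\qquad\partial_\theta f\in H^1,\qquad\partial_\alpha\partial_\beta f\in L^2 .
\end{equation}
Translating in $\beta$ and mollifying, we can approximate them by smooth functions in the corresponding norm. This norm controls $Lf$ in $L^2$, by \eqref{eq:q}. It controls the $L^2$ traces of $\partial_\alpha f$ and $\partial_\theta f$, by integration in $\beta$. It also controls the $L^2$ trace of $\alpha\partial_\beta f$, by integration over the chords $|\alpha|<\sqrt\beta$. Finally,
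\begin{equation}\label{eq:chord}
 \int_\dO\kappa\,\alpha|\partial_\beta f|^2\,d\alpha\,d\theta=\frac12\int_{\alpha^2<\beta<\beta_0}\partial_\alpha\big(\kappa|\partial_\beta f|^2\big)\,d\alpha\,d\beta\,d\theta
\end{equation}
for smooth $f$, and the right hand side is continuous in our norm. Now let $f$ satisfy \eqref{eq:class}, with $\alpha|\partial_\beta f|^2$ integrable on the cap side. Integration over chords shows that $\alpha|\partial_\beta f|^2$ is integrable on the band side too, and that \eqref{eq:chord} holds. Hence \eqref{eq:rellich} holds for such $f$.

By Step 1 and \eqref{eq:rho}, both $d_Tp$ and $\alpha\partial_\beta p$ are in $L^2(\dO)$. On the cap side, \eqref{eq:rho} and \eqref{eq:qr} give $|\alpha||\nabla p|^2\le C|\nabla_Tp|^2\in L^1$. Let $p_\eps$ be a mollification of $p$ in $\theta$ alone. By \eqref{eq:q} we have $m^{-1}\Box=-2\partial_\alpha\partial_\beta+\partial_\theta V_1+V_2$ with smooth vector fields $V_1,V_2$. So $p_\eps$ satisfies \eqref{eq:class}, and $Lp_\eps\to0$ in $L^2$ by Friedrichs' lemma. Apply \eqref{eq:rellich} to $p_\eps$ and let $\eps\to0$. In \eqref{eq:split}, the term $b'$ converges in $L^1$, and so does the first term on the cap side. On the band side the first term is non-negative, and Fatou's lemma proves the claim.

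\emph{Step 3.} Adding the contributions near $\Gamma_\pm$ and away from them, we get
\[ 0=D(X_0;p)\ge\int_\cB(X_0\cdot n)\,\rho(\nabla_Tp)\,dS . \]
So $p$ is constant on $\cB$, say zero. By Step 1, $p$ belongs to $H^1_0$ of each cap. By \eqref{eq:jac}, $\nabla_+p$ and $\nabla_-p$ have the same $L^2$ norm there. With \eqref{eq:qr} and its analogue on the lower cap, this gives $p=0$ on $\dO$. By \eqref{eq:mode}, the extension of $p$ by zero is then a compactly supported solution of $\Box p=0$ in $\R^3$. So $p=0$, a contradiction.
\end{proof}

\subsection{The band}

\begin{proposition}\label{prop:band}
If $\dO$ is analytic, then no mode is constant on $\cB$.
\end{proposition}

\begin{proof}
Let $p$ solve \eqref{eq:mode} and vanish on $\cB$. Its extension by zero solves $\Box p=0$ near $\cB$. So $p=0$ near $\cB$ by Holmgren's theorem \cite[Thm.\ 8.6.5]{Hor}.

Near a critical curve put $\beta=\sigma^2$, so that $\Omega$ becomes the wedge $|\alpha|<\sigma$. Let $U=(\partial_\alpha p,\partial_\sigma p,\partial_\theta p)$. It is square integrable for the measure $\sigma\,d\alpha\,d\sigma\,d\theta$. As $\sigma^{-1}$ is integrable on the wedge, $U$ is integrable for $d\alpha\,d\sigma\,d\theta$. By \eqref{eq:q}, the equation $\sigma\Box p=0$ expresses $\partial_\sigma U_1=\partial_\alpha U_2$ through $\partial_\theta U$ and $U$, with analytic coefficients. Also $\partial_\alpha U_3=\partial_\theta U_1$. In the boundary condition on $\alpha=-\sigma$, the coefficient $n\cdot Md\alpha$ of $U_1$ has non-zero real part. The coefficient $n\cdot Md\beta/2\sigma$ of $U_2$ is analytic, because
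\begin{equation}\label{eq:Oalpha}
 n\cdot Md\beta=O(\alpha)\quad\text{on }\dO .
\end{equation}
So Lemma \ref{lem:wedge} applies, and $p=0$ near $\Gamma$.

If $p\neq0$, choose a point $x_*\in\supp p\subset\overline\Omega$ where $x_1^2+x_2^2$ is maximal. After a rotation about the vertical axis, $x_*=(r_*,0,x_{*3})$ with $r_*>0$. Then $p=0$ where $\psi:=x_1-r_*$ is positive. Since $q(d\psi)=1$, Holmgren's theorem excludes $x_*\in\Omega$. So $x_*$ lies on a cap.

Let $r$ be the distance to $\dO$. As $q(dr)<0$, the equation $q(d\psi+\tau\,dr)=0$ has roots $\tau_2<0<\tau_1$. Solving the eikonal equation near $x_*$, we obtain analytic functions
\[ \alpha=\psi+\tau_1r+O(r^2),\qquad\sigma=-\psi-\tau_2r+O(r^2) \]
with null differentials. Complete them to coordinates by a function $\theta$. Locally $\Omega=\{\alpha>-\sigma\}$ and $(\tau_1-\tau_2)\psi=|\tau_2|\alpha-\tau_1\sigma+O(\alpha^2+\sigma^2)$. So $p$ is supported in a wedge $-\sigma\le\alpha\le C\sigma/2$. The cap is a graph over the horizontal plane, so the edge $\alpha=\sigma=0$ meets $\supp p$ only at $x_*$. Hence $p$ has compact support in $\theta$ for small $\sigma$. The vector $U=(\partial_\alpha p,\partial_\sigma p,\partial_\theta p)$ again satisfies the hypotheses of Lemma \ref{lem:wedge}; here $\Re(n\cdot Md\alpha)\ne0$ because $\tau_1$ is a simple root. So $p=0$ near $x_*$, a contradiction.
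\end{proof}

\section{Creating Attracting Gliding Rays}\label{sec:gliding}

\subsection{The gliding map}
For $\eta\in T^*\dO$ put
\[ R_0(\eta)=q(n)q(\eta)-(Gn\cdot\eta)^2=\det G\cdot\mathsf g(n\times\eta,n\times\eta). \]
Up to a negative factor this is the discriminant of $\tau\mapsto q(\eta+\tau n)$. Its non-trivial zeros lie over $\overline\cB$. They satisfy $\eta\cdot(e_3\times n)\ne0$, because horizontal vectors are spacelike. We set
\[ \Sigma=\{R_0=0,\ \eta\cdot(e_3\times n)>0\},\qquad\T=\Sigma/\R_+ . \]
In the coordinates of Lemma \ref{lem:coord}, $R_0$ is a positive multiple of
\begin{equation}\label{eq:R0}
 4ml\,\alpha\,\eta_\theta^2-(m\eta_\alpha-2m'\alpha\eta_\theta)^2 .
\end{equation}
So $\T$ is a smooth torus. It consists of two sheets over $\cB$, joined along two circles over $\Gamma_\pm$. The Hamilton field of $R_0/|\eta|$ induces a vector field on $\T$, which by \eqref{eq:R0} is transversal to these circles. Over $\cB$ it projects to a non-zero multiple of the null vector $n\times\eta$. We call its orbits \textbf{gliding rays}.

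The two sheets project onto the two null foliations of $\cB$. The height $x_3$ is strictly monotone along null curves, so every leaf runs from $\Gamma_-$ to $\Gamma_+$. Let $\gm_1,\gm_2:\Gamma_-\to\Gamma_+$ be the resulting diffeomorphisms. With suitable numbering, the first return map of the flow to the circle over $\Gamma_-$ is the \textbf{gliding map} $\gm=\gm_2^{-1}\circ\gm_1$. It preserves orientation and depends continuously on $(\Omega,\omega)$ in $C^1$. For ellipsoids with a vertical axis this map was studied by Genin, Khesin and Tabachnikov \cite{GKT}, who showed that it is conjugate to a rotation.

\begin{definition}
The pair $(\Omega,\omega)$ is \textbf{Morse--Smale} if $\gm$ has periodic points and all of them are hyperbolic.
\end{definition}

This is an open condition. If it holds, there are finitely many closed gliding rays. Every other ray tends to an attracting closed ray in forward time and to a repelling one in backward time.

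\subsection{Deforming the band}

\begin{lemma}\label{lem:MS}
Given $\Omega\in\cK$ and $\omega$, there are $\Omega_i\to\Omega$ such that $(\Omega_i,\omega)$ is Morse--Smale.
\end{lemma}

\begin{proof}
Let $0\le h\in C_c^\infty(\cB)$, and move each point $y\in\dO$ to $y+s\,h(y)\,Gn(y)$. For small $s$ the critical curves are unchanged. The derivative of the induced Lorentz metric at $s=0$ is $2h\,\mathrm{II}$. So, where $h>0$, the two upward null directions turn towards each other. Hence $\gm_1$ and $\gm_2$ move in opposite directions. With a suitable orientation of $\Gamma_-$ we get $\partial_s\gm_s\ge0$ at $s=0$. The inequality is strict at the points whose ray meets $\{h>0\}$ before its first return. If $h>0$ on the curve $n_3=0$, then $\partial_s\gm_s>0$ everywhere for small $s$. We call such a family increasing.

In an increasing family the rotation number is continuous, and it is strictly increasing wherever it is irrational \cite[\S11.1]{KH}. After a small deformation it is therefore rational. So a lift $\mathsf F$ of some iterate of $\gm$ has a fixed point. If $\mathsf F=\Id$, use an $h\not\equiv0$ whose support misses one of the closed rays. Then $\mathsf F$ keeps a fixed point and is no longer the identity.

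Now take an increasing family again. For small $s$ of one sign, $\mathsf F_s-\Id$ changes sign, so $\mathsf F_s$ has fixed points. As $\partial_s\mathsf F_s>0$, Sard's theorem shows that for almost every $s$ all of them are hyperbolic.
\end{proof}

\section{Constructing Approximate Modes}\label{sec:quasi}

In this section we prove the following theorem. A family of functions depending on $\lambda\ge1$ is called \textbf{negligible} if all its derivatives are $O(\lambda^{-\infty})$, uniformly up to the boundary.

\begin{theorem}\label{thm:quasi}
Let $(\Omega,\omega)$ be Morse--Smale. For almost every $y_0\in\cB$, and for each of the two points $z_0\in\T$ over $y_0$, there are $w_\lambda\in H^1(\Omega)$ with the following properties. They can be chosen with support in any given neighborhood of $\overline\cB$.
\begin{enumerate}
\item[(a)] $|\fa(w_\lambda,\varphi)|\le\delta_\lambda\|\varphi\|_{H^1}$ for all $\varphi\in H^1(\Omega)$, where $\delta_\lambda=O(\lambda^{-\infty})$.
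\item[(b)] In a fixed neighborhood of $y_0$ in $\overline\Omega$, $w_\lambda$ is smooth and each of its derivatives is polynomially bounded in $\lambda$.
\item[(c)] On $\dO$ near $y_0$, $n\cdot M\nabla w_\lambda$ is negligible and
\[ \nabla_Tw_\lambda=i\lambda e^{iS_\lambda}\big(a\nabla_TS+O(\lambda^{-1/3})\big),\qquad S_\lambda=\lambda S+\lambda^{1/3}S' . \]
Here $S,S',a$ are smooth, $S$ and $S'$ are real, $a(y_0)\neq0$, and $dS(y_0)$ represents $z_0$.
\end{enumerate}
\end{theorem}

We first pass to a problem with non-characteristic boundary. We reduce that problem to a scalar equation on $\dO$, solve the equation along a gliding ray, and finally return to $\Omega$.

\subsection{Unfolding the critical curves}
Near each critical curve introduce a chart $(\alpha,\sigma,\theta)$ with $\beta=\sigma^2$, where $\sigma$ now takes both signs. Take a thin neighborhood of $\{\sigma=\alpha,\ |\alpha|<\delta\}$ in each chart, and a thin neighborhood in $\R^3$ of $\cB\setminus\{\alpha\le\delta/2\}$. Glue them along $\alpha>\delta/2$. The result is a manifold $Z$ with a smooth map to $\R^3$, which folds along $\sigma=0$. It contains a surface $Y$, given by $\sigma=\alpha$ in the charts. We identify $Y$ with its image, a neighborhood of $\overline\cB$ in $\dO$. Let $Z_+$ be the side $\sigma\ge\alpha$ of $Y$.

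We pull back the $3$-form
\begin{equation}\label{eq:form}
 c_\omega^{-1}M\nabla f\cdot\nabla\bar\varphi\,dx=G\nabla f\cdot\nabla\bar\varphi\,dx+i\omega^{-1}dx_3\wedge df\wedge d\bar\varphi
\end{equation}
to $Z$. The Jacobian is a positive multiple of $\sigma$, and
\[ \tilde q:=\sigma q=-m\,\xi_\alpha\xi_\sigma+\sigma(2m'\xi_\alpha\xi_\theta+l\xi_\theta^2). \]
So integration over $Z_+$ defines a hermitian form $\tilde\fa$ with smooth coefficients. In the charts the associated operator is a non-vanishing multiple of $\sigma\Box$. The associated conormal derivative on $Y\setminus\Gamma$, with respect to $dS$, is $\pm c_\omega^{-1}n\cdot M\nabla f$.

The surface $Y$ is non-characteristic everywhere, as $\tilde q(d\sigma-d\alpha)=m>0$. Choose normal coordinates $(r,y)\in[0,r_0)\times Y$ for the principal symbol. Write $f=\nu F$, with a positive smooth factor $\nu$ that turns the underlying density into $dr\,dS$. The last term of \eqref{eq:form} is exact, so it contributes only a boundary term. For compactly supported functions we obtain
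\begin{equation}\label{eq:normal}
 \tilde\fa(\nu F,\nu F')=\langle PF,F'\rangle-\langle(\partial_r+B)F,F'\rangle_{r=0},\qquad P=-\partial_r^2+R(r,y,D_y).
\end{equation}
Here $R$ and $B$ are symmetric differential operators on $Y$, of orders $2$ and $1$. Their principal symbols $\mathsf R$ and $\mathsf b$ have three properties.
\begin{enumerate}
\item[(i)] $\mathsf b\neq0$ on $\Sigma$, since it is a non-zero multiple of $\eta\cdot(e_3\times n)$.
\item[(ii)] $\mathsf R|_{r=0}$ is a positive multiple of $R_0$. This is clear over $\cB$. In the charts, inserting $\xi_\sigma=\tau$ and $\xi_\alpha=\eta_\alpha-\tau$ into $\tilde q$ gives a quadratic whose discriminant is the negative of \eqref{eq:R0}.
\item[(iii)] $R_1:=\partial_r\mathsf R|_{r=0}$ is positive on $\Sigma$. This means that $r$ has negative second derivative along bicharacteristics tangent to $Y$. Over $\cB$ these are straight lines, and the claim follows from strict convexity. Over $\Gamma$ tangency means $\xi_\alpha=\xi_\sigma=0$, and there $H_{\tilde q}^2(\sigma-\alpha)=-ml\xi_\theta^2<0$.
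\end{enumerate}

\subsection{Reducing to the boundary}
The next lemma is an operator version of the Airy boundary layer for whispering gallery waves, cf.\ \cite{BB}. Pseudodifferential operators on $\dO$ have symbols of type $(1,0)$, and symbol expansions proceed in steps of $1/3$. Let $\cS^\mu$ be the class of $r$-dependent operators whose symbols are asymptotic sums of terms
\[ |\eta|^{\mu+1/3-j/3}\,k_j\big(|\eta|^{2/3}r,\,y,\,\eta/|\eta|\big),\qquad j=0,1,\dots, \]
with $k_j$ smooth and Schwartz in the first variable. These symbols satisfy
\[ |r^i\partial_r^j\partial_y^\gamma\partial_\eta^{\gamma'}k|\le C\langle\eta\rangle^{\mu+1/3+2(j-i)/3-|\gamma'|}, \]
so the usual calculus applies with $r$ as a parameter. Composition with a tangential operator of order $\mu'$ adds $\mu'$ to the order, and a commutator adds $\mu'-1$. A factor $r$ lowers the order by $2/3$, and $\partial_r$ raises it by $2/3$. Restriction to $r=0$ gives an ordinary operator of order $\mu+1/3$. An element of $\cS^0$ is bounded from $H^s$ to $L^2(\R_+;H^s)$. It is pseudolocal, and smoothing for $r>0$, so we may cut it off at small $r$.

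\begin{lemma}\label{lem:airy}
There are $K\in\cS^0$, a symmetric operator $Q$ of order $2$ on $\dO$, and a conic neighborhood $\cN$ of $\Sigma$ such that
\[ PK\equiv KQ,\qquad(\partial_r+B)K|_{r=0}\equiv0 . \]
Here $\equiv$ means that the difference is smoothing microlocally in $\cN$. In $\cN$ the operator $K|_{r=0}$ is elliptic of order $0$, and the symbol of $Q$ is
$\mathsf R|_{r=0}+\varkappa R_1^{2/3}+O(|\eta|)$,
where $-\varkappa$ is the first zero of $\Ai$.
\end{lemma}

\begin{proof}
Choose $\cN$ so that $\mathsf b\ne0$ and $R_1>0$ there. Write $Q=R|_{r=0}+Q'$, with $Q'$ of order $4/3$. Then
\[ PK-KQ=\big(-\partial_r^2+R-R|_{r=0}\big)K-KQ'+[R|_{r=0},K]. \]
This lies in $\cS^{4/3}$, and the commutator is of lower order. The leading symbol is $(\mathsf A-q_0')k_0$, where $\mathsf A=-\partial_r^2+rR_1$ and $k_0,q_0'$ are the leading symbols of $K,Q'$. The operator $(\partial_r+B)K|_{r=0}$ has order $4/3$ and leading symbol $\mathsf b\,k_0|_{r=0}$. Both leading symbols vanish if $k_0$ is the Dirichlet ground state of $\mathsf A$, normalized in $L^2(\R_+)$, and $q_0'$ is its eigenvalue:
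\[ k_0=\mathrm{const}\cdot R_1^{1/6}\Ai(R_1^{1/3}r-\varkappa),\qquad q_0'=\varkappa R_1^{2/3}. \]

Suppose that the two errors have order $4/3-j/3$, with $j\geq1$ and with leading symbols $\epsilon$ and $\epsilon_\partial$. Adding terms $k_j$ and $q_j'$ of orders $-j/3$ and $4/3-j/3$ removes these leading symbols if
\[ (\mathsf A-q_0')k_j=q_j'k_0-\epsilon,\qquad\mathsf b\,k_j|_{r=0}=-\epsilon_\partial . \]
To solve this, subtract from $k_j$ a Schwartz function with the required boundary value. Then choose $q_j'$ so that the new right hand side is orthogonal to $k_0$, and invert $\mathsf A-q_0'$ on $k_0^\perp$. The solution is Schwartz and depends smoothly on the parameters. Asymptotic summation gives the two relations.

By \eqref{eq:normal} they imply $K^*KQ\equiv Q^*K^*K$. Here $K^*K-I$ is a pseudodifferential operator of order $-1/3$ in $\cN$. Replace $K$ by $K(K^*K)^{-1/2}$ and $Q$ by $(K^*K)^{1/2}Q(K^*K)^{-1/2}$, with microlocal square roots. This changes $Q$ in order $2/3$ only, and now $Q\equiv Q^*$. Shrink $\cN$, cut off $Q$ outside it, and take the symmetric part. Finally, $BK|_{r=0}\equiv-\partial_rK|_{r=0}$. The right hand side is elliptic of order $1$, since $\Ai'(-\varkappa)\neq0$, and so is $B$.
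\end{proof}

\subsection{Escaping to infinite frequency}
Fix real functions $S,S'$ near a point of $\cB$, with $dS\ne0$, and let $S_\lambda$ be as in Theorem \ref{thm:quasi}. A \textbf{WKB family} is a family $e^{iS_\lambda}a_\lambda$, where $a_\lambda$ has fixed compact support and $\lambda^{-C}a_\lambda$ is bounded in $C^\infty$ for some $C$. Its frequency set is the graph of $dS$ over that support. In the next lemma, closed rays play the role of the radial sinks in \cite{CS,DZ}.

\begin{lemma}\label{lem:escape}
Let $(\Omega,\omega)$ be Morse--Smale, and let $I\subset\T$ be a compact segment of a non-closed gliding ray. Let $\cO\subset\cN$ be a conic neighborhood of the closure of its forward orbit. Then $I$ has a conic neighborhood $V$ with the following property. For every WKB family $f_\lambda$ with frequency set in $V$ there are $g_\lambda,u_\lambda\in C^\infty(\dO)$ such that
\begin{enumerate}
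\item[(a)] $Qg_\lambda+f_\lambda-u_\lambda$ is negligible;
\item[(b)] $u_\lambda$ is supported in a fixed compact subset of $\cB$, and $\|u_\lambda\|_{H^{-1}}=O(\lambda^{-\infty})$;
\item[(c)] $\|g_\lambda\|_{H^{-s}}=O(\lambda^{C-s})$ for all $s\ge0$, with $C$ independent of $s$, and $Ag_\lambda$ is negligible for every pseudodifferential operator $A$ with $\WF'(A)\cap\cO=\emptyset$.
\end{enumerate}
The same holds for the backward orbit.
\end{lemma}

\begin{proof}
Let $\Lambda=(1-\Delta_\dO)^{1/4}$ and $T=\Lambda^{-1}Q\Lambda^{-1}$. This is a symmetric operator of order one. So $e^{-itT}$ is unitary on $L^2$ and bounded on every Sobolev space \cite[\S23.1]{Hor}. Let $T_0$ be its principal symbol and $\phi_t$ the Hamilton flow of $T_0$. On $\T$ its orbits are the gliding rays.

Let $\gamma$ be the closed ray to which $I$ tends, and let $\vartheta\in(0,1)$ be its multiplier in $\T$. The flow preserves the form $\eta\,dy$. On $\Sigma$ this form is non-zero, and it annihilates the flow direction and the radial direction. Hence the covector over $\gamma$ is multiplied by $\vartheta^{-1}$ in one period. Since $T_0$ is conserved, the defining function $T_0/|\eta|$ of $\T$ has multiplier $\vartheta$ as well. So $\gamma$ attracts a full neighborhood in the cosphere bundle, and $|\eta|$ grows exponentially there.

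We can therefore choose open conic neighborhoods $V_0\Subset V_1$ of $\gamma$, and $\tau>0$, as follows. The closure of the forward orbit of $V_1$ lies in $\cO$ and in the basin of $\gamma$. The map $\phi_\tau$ sends $\overline V_1$ into $V_0$ and multiplies $|\eta|$ by at least $5$. Choose also $t_0$ and $V$ such that $\phi_{t_0}(\overline V)\subset V_0$, and $\phi_t(\overline V)\subset\cO$ for $0\le t\le t_0$.

Let $\Pi_\mu$, $\mu\ge1$, be a bounded family of operators of order zero. We take their full symbols to be supported in $V_1\cap\{|\eta|\ge\mu\}$ and equal to $1$ on $V_0\cap\{|\eta|\ge2\mu\}$. By Egorov's theorem, for $t$ in a bounded interval, $e^{-itT}\Pi_\mu e^{itT}$ has a symbol supported in the image under $\phi_t$ of the support of the symbol of $\Pi_\mu$. This holds up to a smoothing operator that is $O(\mu^{-\infty})$, because $\mu^N\Pi_\mu$ is a bounded family of order $N$ for each $N$. The term of order $1/3$ in $T$ does not affect the usual proof, since commutation with it lowers orders by $2/3$. In particular,
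\begin{equation}\label{eq:egorov}
 \|(1-\Pi_{2\mu})e^{-i\tau T}\Pi_\mu\|_{L^2\to H^s}=O(\mu^{-\infty})\qquad\text{for all }s .
\end{equation}

Put $\mu_j=c\,2^j\lambda$, with $c>0$ small, and
\[ F_0=\Lambda^{-1}f_\lambda,\qquad F_1=\Pi_{\mu_1}e^{-it_0T}F_0,\qquad F_{j+1}=\Pi_{\mu_{j+1}}e^{-i\tau T}F_j\quad(j\ge1). \]
By non-stationary phase, $F_0$ is microlocalized in $V$, at $|\eta|$ comparable to $\lambda$. So $F_1-e^{-it_0T}F_0$ is negligible. For $j\ge1$, \eqref{eq:egorov} gives
\[ \|F_{j+1}-e^{-i\tau T}F_j\|_{H^s}\le C_{s,N}\,\mu_j^{-N}\|F_{j-1}\|_{L^2}. \]
By unitarity it follows that $\|F_j\|_{L^2}\le C\|F_0\|_{L^2}$ for all $j$. Hence all partial sums of these errors are uniformly negligible, and
\begin{equation}\label{eq:Fj}
 \|F_j\|_{H^{-s}}\le C_s\,\mu_j^{-s}\lambda^C\qquad(j\geq 0,\ s\ge0).
\end{equation}

We stop at $j=N:=\lceil\lambda\rceil$ and move the last term away from $\Gamma$. Every point of $\overline V_1$ is carried over $\cB$ at some positive time. So there is a finite microlocal partition of unity $(A_i)_{i\geq1}$ near $\overline V_1$, with times $t_i>0$, such that $\phi_{t_i}(\WF'A_i)$ lies over $\cB$. Set
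\[ g_\lambda=-i\Lambda^{-1}\Big(\int_0^{t_0}e^{-itT}F_0\,dt+\sum_{j=1}^{N-1}\int_0^\tau e^{-itT}F_j\,dt+\sum_i\int_0^{t_i}e^{-itT}A_iF_N\,dt\Big). \]
When we apply $Q=\Lambda T\Lambda$, the sum telescopes. Up to a negligible term,
\[ Qg_\lambda+f_\lambda=\Lambda\sum_ie^{-it_iT}A_iF_N . \]
The right hand side is negligible outside a compact subset of $\cB$. Its $H^{-1}$ norm is at most $C\|F_N\|_{H^{-1/2}}\le C2^{-\lambda/2}\lambda^C$. Multiplying it by a cutoff gives $u_\lambda$, and proves (a) and (b). Part (c) follows from \eqref{eq:Fj} and from Egorov's theorem applied to each term. For the backward orbit, reverse the time.
\end{proof}

\subsection{Solving the boundary equation}
We require two things of $y_0\in\cB$. It does not lie on the projection of a closed ray, and the two points of $\T$ over it lie on different rays. The first condition excludes finitely many curves. The second excludes a measurable set which meets each null curve in countably many points, because the two foliations are transversal. So almost every $y_0$ qualifies.

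Fix $z_0$ over $y_0$. Choose coordinates $(t,S)$ centered at $y_0$ such that $dS$ takes values in the sheet of $\Sigma$ containing $z_0$. The rays on this sheet project to the curves $S=\mathrm{const}$, and we let $t$ increase along them. We solve $Q(e^{iS_\lambda}a_\lambda)=0$ near $y_0$ to infinite order, with $a_\lambda\sim\sum_{j\geq0}\lambda^{-j/3}a_j$. The term of order $\lambda^2$ vanishes. The term of order $\lambda^{4/3}$ gives
\[ \partial_\eta\mathsf R(0,y,dS)\cdot dS'+\varkappa R_1(y,dS)^{2/3}=0, \]
an equation along the $t$-lines with a real solution $S'$. The remaining terms give linear transport equations for the $a_j$ along these lines. We solve them with $a_0(y_0)\ne0$ and with all $a_j$ supported in $|S|\le\delta'$.

Let $\chi_0(t)$ equal $1$ for $|t|\le\delta_0$ and $0$ for $|t|\ge2\delta_0$. Up to a negligible term, $Q(\chi_0e^{iS_\lambda}a_\lambda)$ is the sum of two WKB families $f^\pm_\lambda$, supported in $\{\delta_0\le\pm t\le2\delta_0,\ |S|\le\delta'\}$. Let $I_\pm\subset\T$ be the segments over $\{\delta_0\le\pm t\le2\delta_0,\ S=0\}$ of the ray through $z_0$. By the choice of $y_0$, the closures of the forward orbit of $I_+$ and of the backward orbit of $I_-$ contain no point over $y_0$. Choose conic neighborhoods $\cO_\pm\Subset\cN$ of them whose closures have the same property. For small $\delta'$, Lemma \ref{lem:escape} applies to $f_\lambda^\pm$. Put
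\[ g=\chi_0e^{iS_\lambda}a_\lambda+g^+_\lambda+g_\lambda^-,\qquad u=u^+_\lambda+u^-_\lambda . \]
Then $Qg-u$ is negligible, and $g-e^{iS_\lambda}a_\lambda$ is negligible near $y_0$. The family $g$ is microlocalized in $\cN$, and smoothing operators map it to negligible families. It is negligible outside any neighborhood of $\overline\cB$, because $u$ vanishes there and $Q$ is elliptic in the part of $\cN$ lying there.

\subsection{Returning to the container; proof of Theorem \ref{thm:quasi}}
By the last remarks, $Kg$ is negligible outside any neighborhood of $\overline\cB$ in $Z_+$. Let $\zeta$ be a cutoff which equals $1$ near $\overline\cB$ and has support close to $\overline\cB$. Put $W=\zeta\nu Kg$, extended by zero to $\sigma\ge\alpha$ in the charts. By Lemma \ref{lem:airy}, up to negligible terms,
\begin{equation}\label{eq:W}
 P(\zeta Kg)=\zeta_1Ku,\qquad(\partial_r+B)(\zeta Kg)|_{r=0}=0 .
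\end{equation}
Here $\zeta_1$ is a cutoff supported near $\supp u$, and so away from the fold.

Define $w=w_\lambda$ on $\Omega$ by $w=W$ near the band, and by $w(\alpha,\beta,\theta)=W(\alpha,\sqrt\beta,\theta)$ near $\Gamma$. For fixed $\lambda$ we have $|\nabla w|\le C/\sigma$, so $w\in H^1(\Omega)$. Statements (b) and (c) follow from the form of $g$ near $y_0$, from \eqref{eq:W}, and from the ellipticity of $K|_{r=0}$.

To prove (a), let $\varphi\in C^\infty(\overline\Omega)$ and apply Green's formula to $\fa(w,\varphi)$. In the charts the domain of integration is the wedge $\sigma\ge|\alpha|$. The term $\zeta_1Ku$ contributes at most $C\|u\|_{H^{-1}}\|\varphi\|_{H^1}$. The negligible terms in \eqref{eq:W} contribute $O(\lambda^{-\infty})\|\varphi\|_{H^1}$; for the interior term we use that $\sigma^{-1}$ is integrable on the wedge. There remains the face $\sigma=-\alpha$, which is a part of the cap. We have imposed no condition on this face, and must show that
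\begin{equation}\label{eq:goal}
 \|n\cdot M\nabla w\|_{L^2(\dO\cap\{-\delta<\alpha<0\})}=O(\lambda^{-\infty}).
\end{equation}

The function $W(\alpha,-\sqrt\beta,\theta)$ does satisfy this estimate, by the boundary condition on $Y$. So it suffices to prove it for the odd function
\[ W_1(\alpha,\sigma,\theta)=W(\alpha,\sigma,\theta)-W(\alpha,-\sigma,\theta),\qquad|\sigma|\le-\alpha\le\delta, \]
evaluated at $\sigma=\sqrt\beta$. This function vanishes near $\alpha=-\delta$. The operator $\sigma\Box$ changes sign under $\sigma\mapsto-\sigma$, so $\sigma\Box W_1$ is negligible. At $\sigma=0$ the operator $\sigma\Box$ reduces to $(-m\partial_\alpha+m_1)\partial_\sigma$, with $m_1$ smooth. Integrating in $\alpha$ from $-\delta$, we see that $W_2=\partial_\sigma W_1|_{\sigma=0}$ is negligible. By \eqref{eq:Oalpha}, the function $\sigma W_2$ then satisfies \eqref{eq:goal}.

The remainder $W_3=W_1-\sigma W_2$ is $\sigma^3$ times a smooth function. So $\sigma\Box W_3$ is negligible and vanishes at $\sigma=0$, and hence $\sup|\Box W_3|=O(\lambda^{-\infty})$. Regard $W_3$ as a function on
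\[ \mathcal T=\{0<\beta<\alpha^2,\ -\delta<\alpha<0\}\subset\R^3, \]
the region outside $\Omega$ between the cap and the null surface $\beta=0$. Its gradient vanishes on $\beta=0$ and on $\alpha=-\delta$. We use \eqref{eq:rellich} on $\mathcal T$, with $G$ in place of $M$ and with $X=e^{\pm x_3}\partial_3$. The integration by parts is justified because all integrands are smooth in $(\alpha,\sigma,\theta)$. The interior form is
\[ \pm e^{\pm x_3}\big(|\xi_1|^2+|\xi_2|^2+(\omega^{-2}-1)|\xi_3|^2\big). \]
The boundary form on the cap is the energy flux through a spacelike surface. It has a fixed sign, and its modulus is at least $c(|\xi_T|^2+|\alpha||\xi|^2)$. Indeed, up to sign the conormal is the sum of an upward null covector and a positive multiple of $dx_3$ of size comparable to $|\alpha|$. The flux form of the null covector is non-negative, with kernel spanned by that covector. The flux form of $dx_3$ is positive definite.

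Choose the sign in $X$ so that the interior form and the boundary form have opposite signs. Then
\[ \int_{\dO\cap\partial\mathcal T}\big(|\nabla_TW_3|^2+|\alpha||\nabla W_3|^2\big)\,dS\le C\int_{\mathcal T}|\Box W_3|^2\,dx=O(\lambda^{-\infty}). \]
Since $|n\cdot M\xi|\le C(|\xi_T|+|\alpha||\xi|)$, this proves \eqref{eq:goal} and completes the proof. \qed

\section{Removing the Modes}\label{sec:proof}

\subsection{Selecting a mode}
We extend velocities by zero to $\R^3$. Let $(\mathsf e_j)$ be a dense sequence in the unit sphere of $L^2(\R^3;\C^3)$. Let $\cK_j$ be the set of $\Omega\in\cK$ having an eigenvalue in $[1/j,1-1/j]$ for which the projection of $\mathsf e_j$ onto the eigenspace has norm at least $3/4$. Since $2(3/4)^2>1$, this eigenvalue is unique. We denote it by $E(\Omega)$, the projection by $v_\Omega$, and the corresponding mode by $p_\Omega$. A container has a non-zero eigenvalue if and only if it lies in some $\cK_j$.

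\begin{lemma}\label{lem:select}
The set $\cK_j$ is closed and $E$ is continuous on it. If $\Omega_i\to\Omega$ in $\cK_j$, then every weak limit point of $v_{\Omega_i}$ is a non-zero eigenvector of $\cP_\Omega$ with eigenvalue $E(\Omega)$. In the interior of $\cK_j$, the points where $\Omega\mapsto v_\Omega\in L^2$ is continuous are dense.
\end{lemma}

\begin{proof}
Let $\Omega_i\in\cK_j$ converge to $\Omega\in\cK$. Pass to a subsequence for which $E(\Omega_i)\to\omega$, $v_{\Omega_i}\rightharpoonup v$ and $\|v_{\Omega_i}\|\to c\ge3/4$. Then $v$ vanishes outside $\Omega$ and is divergence free in $\R^3$, and $(\omega-iJ)v$ is curl free in $\Omega$. So $\cP_\Omega v=\omega v$. Also $\|v\|\le c$ and $\langle v,\mathsf e_j\rangle=c^2$. Therefore $\Omega\in\cK_j$, $E(\Omega)=\omega$ and
\[ c^2=\langle v,v_\Omega\rangle\le c\,\|v_\Omega\| . \]
This proves the first two statements, and shows that $\|v_\Omega\|$ is upper semicontinuous. A semicontinuous function on a Baire space has a dense set of points of continuity. At such a point $c=\|v_\Omega\|$. Then $v=v_\Omega$, and the convergence is strong.
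\end{proof}

We call these points of continuity \textbf{regular}. When we compare modes of nearby containers, we pull them back by diffeomorphisms close to the identity and normalize them to have mean zero. Weak or strong convergence of the velocities then gives weak or strong convergence of the modes in $H^1$.

\subsection{Restoring the frequency}

\begin{lemma}\label{lem:tune}
Let $\Omega$ be a regular interior point of $\cK_j$. There is a vector field $X$, supported in a closed ball disjoint from $\overline\cB$, with the following property. Whenever $\Omega_i\to\Omega$, there are $s_i\to0$ such that $E\big((\Id+s_iX)\Omega_i\big)=E(\Omega)$ for large $i$.
\end{lemma}

\begin{proof}
Write $p=p_\Omega$ and $\omega=E(\Omega)$. By Proposition \ref{prop:caps} and Lemma \ref{lem:trace}(a), there is an $X$ supported near a point of a cap with $D(X;p)\ne0$. Let $\omega_s$, $p_s$ and $\fa_s$ be the frequency, the mode and the form of $(\Id+sX)\Omega$, pulled back to $\Omega$. Then $\fa_s(p_s,p)=0=\fa(p_s,p)$, and $p_s\to p$ in $H^1$. Subtracting the two equations and using $\partial_\omega M=-M^2$, we get
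\[ s\big(D(X;p)+o(1)\big)=(\omega_s-\omega)\big(\|v_\Omega\|^2+o(1)\big). \]
So for each small $s>0$ the numbers $\omega_{\pm s}-\omega$ have opposite signs. By continuity of $E$, the same holds with $\Omega_i$ in place of $\Omega$ when $i$ is large. The intermediate value theorem gives a suitable $s_i\in(-s,s)$, and $s$ was arbitrary.
\end{proof}

\subsection{Rippling the wall}

\begin{proposition}\label{prop:ripple}
Let $\Omega$ be a regular interior point of $\cK_j$ such that $(\Omega,E(\Omega))$ is Morse--Smale. Then $p_\Omega$ is constant on the band.
\end{proposition}

\begin{proof}
Write $p=p_\Omega$ and $\omega=E(\Omega)$, and take $X$ from Lemma \ref{lem:tune}. Let $y_0$, $z_0$ and $w_\lambda$ be as in Theorem \ref{thm:quasi}, with $\lambda\in\mathbb N$. We take $w_\lambda$ supported in a fixed compact set disjoint from the ball that contains $\supp X$. In this proof $(r,y)$ are Euclidean normal coordinates near $y_0$. Let $\chi\ge0$ be a smooth function on $\dO$, supported close to $y_0$. Put
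\[ \eps_\lambda=\sqrt{\delta_\lambda}+e^{-\lambda},\qquad h_\lambda=\eps_\lambda\,\chi\,(1+\cos S_\lambda),\qquad\mathcal L_\lambda=\{0<r\le h_\lambda(y)\}. \]
Since $\eps_\lambda=O(\lambda^{-\infty})$, we have $h_\lambda\to0$ in $C^\infty$. So $\Omega\setminus\mathcal L_\lambda\to\Omega$ in $\cK$. By Lemma \ref{lem:tune} there are containers
\[ \Omega_\lambda=(\Id+s_\lambda X)(\Omega\setminus\mathcal L_\lambda)\to\Omega\qquad\text{with}\quad E(\Omega_\lambda)=\omega . \]
Let $p_\lambda$ be their modes, and put $\psi_\lambda(y)=p_\lambda(h_\lambda(y),y)$. As $\Omega$ is regular, Lemma \ref{lem:trace}(b) shows that $\psi_\lambda\to p|_\dO$ in $H^1$ near $\supp\chi$.

Extend $p_\lambda$ to $\mathcal L_\lambda$ by $p_\lambda(r,y)=\psi_\lambda(y)$. After a cutoff near $\supp X$, which changes nothing on $\supp w_\lambda$, this is a bounded family in $H^1(\Omega)$. The part of $\fa(p_\lambda,w_\lambda)$ that comes from $\Omega\setminus\mathcal L_\lambda$ vanishes, by \eqref{eq:mode} for $\Omega_\lambda$. So Theorem \ref{thm:quasi}(a) gives
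\[ \int_{\mathcal L_\lambda}\nabla p_\lambda\cdot\overline{M\nabla w_\lambda}\,dx=O(\delta_\lambda). \]
By Theorem \ref{thm:quasi}(b), replacing the integrand by its value at $r=0$ costs $O(\eps_\lambda^2\lambda^C)$. By Theorem \ref{thm:quasi}(c) and \eqref{eq:rho}, at $r=0$ we have
$M\nabla w_\lambda=i\lambda e^{iS_\lambda}(aM_T\nabla_TS+O(\lambda^{-1/3}))$.
We divide by $\lambda\eps_\lambda$ and use that $M_T$ is hermitian. This gives
\[ \int_\dO\chi\,(1+\cos S_\lambda)\,e^{-iS_\lambda}\,\bar a\;M_T\nabla_T\psi_\lambda\cdot\nabla_TS\;dS\longrightarrow0 . \]
Here $\nabla_T\psi_\lambda\to\nabla_Tp$ strongly in $L^2$, while $(1+\cos S_\lambda)e^{-iS_\lambda}\rightharpoonup1/2$ weakly. Since $\chi\ge0$ was arbitrary, $M_T\nabla_Tp\cdot\nabla_TS=0$ near $y_0$.

The two choices of $z_0$ give linearly independent vectors $\nabla_TS$. So $\nabla_Tp=0$ near almost every $y_0\in\cB$. As $p\in H^1_{\rm loc}(\cB)$, it is constant on $\cB$.
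\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:select} and Baire's theorem, it suffices to show that each $\cK_j$ has empty interior. Suppose not. Let $\cU$ be the set of interior points $\Omega$ of $\cK_j$ for which $(\Omega,E(\Omega))$ is Morse--Smale. It is open, because $E$ is continuous.

The set $\cU$ is not empty. To see this, take a regular interior point $\Omega$ and put $\omega=E(\Omega)$. Take $\Omega_i\to\Omega$ from Lemma \ref{lem:MS}, and correct these containers by Lemma \ref{lem:tune}. For large $i$ the correction takes place inside a cap, so it does not change the gliding map at the frequency $\omega$. The corrected containers lie in $\cU$.

Choose $\Omega^*\in\cU$ with analytic boundary, and regular points of $\cU$ converging to $\Omega^*$. By Proposition \ref{prop:ripple} their modes are constant on their bands. By Lemma \ref{lem:select}, a subsequence converges weakly in $H^1$ to a mode of $\Omega^*$, and the frequencies converge as well. The traces then converge in $L^2$, so the limit is constant on the band of $\Omega^*$. This contradicts Proposition \ref{prop:band}.
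\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cascade}]
Let $v'(t)$ be the projection of $v(t)$ onto $(\ker\cP_\Omega)^\perp$. Its norm is a non-zero constant, and its spectral measure is continuous. The embedding of $L^2$ into the dual of $H^s(\Omega)$ is compact. So by the RAGE theorem \cite[Thm.\ XI.115]{RS}, the time averages of $\|v'(t)\|^2_{(H^s)^*}$ tend to zero. Now average the inequality
\[ \|v'(0)\|_{L^2}^2=\langle v(t),v'(t)\rangle\le\|v(t)\|_{H^s}\|v'(t)\|_{(H^s)^*} \]
over $[0,T]$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\appendix
\section{Uniqueness in a Wedge}\label{app}

The following variant of Holmgren's theorem was used in Proposition \ref{prop:band}. The proof follows Ovsyannikov's method \cite{Ovs}.

\begin{lemma}\label{lem:wedge}
Let $I$ be a compact interval or the circle, let $C>0$, and put
$\mathcal W=\{(\alpha,\sigma):0<\sigma<\sigma_0,\ -\sigma<\alpha<C\sigma\}$.
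Let $U=(U_1,U_2,U_3)$ be an integrable function of $(\alpha,\sigma)\in\mathcal W$ and $\theta$. Assume that $U$ is supported in $\theta\in I$ and vanishes near the open side $\alpha=C\sigma$. Suppose that
\[ (\partial_\sigma U_1,\partial_\alpha U_2,\partial_\alpha U_3)=A_1\partial_\theta U+A_0U,\qquad U_1=c_2U_2+c_3U_3\ \text{ on }\alpha=-\sigma, \]
with coefficients that are analytic near $\overline{\mathcal W}\times I$. Then $U=0$ for small $\sigma$.
\end{lemma}

\begin{proof}
For a distribution $f$ supported in $I$, let $\|f\|_s$ be the supremum of $|\langle f,h\rangle|$ over all $h$ that are holomorphic and bounded by $1$ in the complex $s$-neighborhood of $I$. This is a norm, and $\|f\|_s\le\|f\|_{L^1}$. Put $F=A_1\partial_\theta U+A_0U$. For small $s_0$, Cauchy's estimates give
\[ \|F(\alpha,\sigma)\|_s\le\frac{C_1}{s-s'}\,\|U(\alpha,\sigma)\|_{s'},\qquad0<s'<s\le s_0 . \]

We recover $U_2$ and $U_3$ by integrating $F_2$ and $F_3$ in $\alpha$ from the side $\alpha=C\sigma$. We recover $U_1$ by integrating $F_1$ in $\sigma$ from the boundary of $\mathcal W$. For $\alpha>0$ the initial value is zero. For $\alpha<0$ it is $c_2U_2+c_3U_3$ at $(\alpha,|\alpha|)$, which is again bounded by an integral of $\|F\|_s$ in $\alpha$. The function $\tau=(C+1)\sigma-\alpha$ increases at rate at least one along all these paths of integration. For small $t$, Fubini's theorem therefore gives
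\[ N(s,t):=\int_{\mathcal W\cap\{\tau<t\}}\|U\|_s\le C_2\int_{\mathcal W}(t-\tau)_+\|F\|_s\le\frac{C_1C_2}{s-s'}\int_0^tN(s',t')\,dt' . \]
Iterate this $k$ times, with steps $s-s'=s_0/2k$. The result is
\[ N(s_0,t)\le\frac{(2C_1C_2\,k\,t/s_0)^k}{k!}\,\|U\|_{L^1}, \]
which tends to zero as $k\to\infty$ if $t$ is small.
\end{proof}

\end{document}
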